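\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Poi}{\mathsf{P}}
\newcommand{\Ant}{\mathsf{A}}
\newcommand{\pr}[1]{\textnormal{\textsc{#1}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Tight Average-Case Reductions to Quantum PCA:\\ Hardness Against All Collective Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
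Measuring many copies of a quantum state jointly can reduce the number of copies needed to learn it. When the state has hidden structure, however, the best measurements are often not known to be efficient. Existing evidence that this obstacle is real mostly concerns restricted measurements, commuting states or cryptographic constructions. We give tight reduction-based lower bounds for a basic noncommuting problem, which hold against every polynomial-time quantum algorithm. The problem is to distinguish $I/d$ from the spiked state $(I+\theta vv^\dagger)/(d+\theta)$. Our results are:
\begin{itemize}
\item For $k$-sparse $v$, the copy complexity is $\tilde\Theta(dk/\theta^2)$. If planted clique is hard for quantum computers, efficient algorithms need $d^{1-o(1)}\min\{k^2,d\}/\theta^2$ copies, at every polynomial sparsity and every polynomially small $\theta$. This is tight. For product vectors $v$ we obtain the analogous tight bound from tensor PCA.
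\item Both bounds follow from an unconditional simulation theorem. An efficient quantum algorithm turns one classical Gaussian observation of a well-conditioned state $\rho$ into $n$ copies of $\rho$. It loses only a constant factor in information once $n\ge d^{2+\gamma}$, and the exponent $2$ is optimal.
\end{itemize}
We follow the strategy of Brennan and Bresler, who reduce to a Gaussian stand-in for the empirical covariance matrix and then regenerate the samples. The new difficulty is that the Gaussian noise must be removed from the output. We cancel it against Wishart matrices and antisymmetric states.
\end{abstract}

\section{Introduction}

A density matrix is the quantum counterpart of a covariance matrix, and finding its leading eigenvector from copies of the state is the quantum form of principal component analysis \cite{LMR14}. Learning a general state in dimension $d$ takes on the order of $d^2$ copies \cite{HHJ17,OW16}. As in classical statistics, one hopes to do better when the eigenvector is structured, for instance sparse in a known basis \cite{CKSW21} or a product across subsystems.

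The simplest model for this task has one spike on a flat background. Given $n$ copies of a state $\rho$ on $\C^d$, we wish to test
$$H_0:\rho=\frac Id\qquad\text{against}\qquad H_1:\rho=\rho_v:=\frac{I+\theta vv^\dagger}{d+\theta},$$
where $v$ is an unknown $k$-sparse unit vector and $0<\theta\le1$. A joint, or \emph{collective}, measurement that searches over all supports succeeds with $\tilde O(dk/\theta^2)$ copies. The natural efficient tests need $\tilde O(d\min\{k^2,d\}/\theta^2)$ copies. When $k\le\sqrt d$, the efficient test simply measures each copy in the standard basis. A quantum computer holding all of the copies at once has far more freedom than this.

\begin{question}\label{q}
Can a polynomial-time algorithm with collective measurements approach the statistical limit? If it cannot, how many copies does it need?
\end{question}

Classically, such questions are answered by average-case reductions from planted clique \cite{BR13,GMZ17,BBH18,BB19,BB20}. The quantum theory is much less developed. Chen, Gong, Haferkamp and Quek \cite{CGHQ25} extend the low-degree method to quantum data, and use it to give evidence of information-computation gaps for restricted classes of measurements. They also show average-case hardness for learning stabilizers with noise and for agnostic learning of product states. Pseudorandom states \cite{JLS18} give gaps against all efficient measurements, for ensembles designed for that purpose. Any classical hard problem can also be encoded in diagonal states, but then collective measurements are irrelevant. To our knowledge, no earlier reduction gives any gap for Question~\ref{q}.

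We answer the question for all polynomial scalings of $k$ and $1/\theta$. Under the planted clique conjecture, the simple efficient tests are optimal. In particular, when $k\le\sqrt d$, no efficient collective measurement improves on the standard basis by a polynomial factor.

\subsection{Earlier Reductions and the Cost of Preparing Copies Independently}

There are two obvious ways to turn a classical reduction into a quantum one. Both are too weak to show a gap.
\begin{itemize}
\item \textbf{One copy per sample.} A normalized sample from $\mathcal N(0,I+\theta vv^\top)$ is approximately one copy of $\rho_v$. Classical sparse PCA is hard only up to about $k^2/\theta^2$ samples, which is below the quantum statistical limit $dk/\theta^2$.
\item \textbf{Many copies of an estimate.} Given $Y=\rho+\sigma G$ with $G$ a Gaussian Hermitian matrix, one could prepare $n$ copies of $Y$. The noise moves the state by $\sigma d$ in Hilbert--Schmidt norm, and $n$ copies reveal a displacement of order $n^{-1/2}$ \cite{BOW19}. So this needs $\sigma^2\lesssim1/(nd^2)$. But near $I/d$, $n$ copies only determine each coordinate of $\rho$ up to variance $1/(nd)$. A factor of the dimension is lost.
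\end{itemize}

Brennan and Bresler \cite{BB19} overcame a similar loss for classical sparse PCA. They observed that the adjacency matrix of a planted clique instance should play the role of the \emph{empirical covariance matrix}, so that its noise accounts for the sampling fluctuations. They split this matrix into independent pieces, used the closeness of Wishart and Gaussian ensembles \cite{BDER16,JL15}, and then drew samples conditionally on the matrix. We use the same idea. Copies of a quantum state have no empirical covariance matrix to condition on, because the relevant observables do not commute. Our main work is to find a replacement for that last step.

\subsection{Main Results and Organization}

\paragraph{From a Gaussian matrix to copies.} Our first theorem is unconditional. Its formal versions are Theorem~\ref{thm:main} and Corollary~\ref{cor:copies}.

\begin{theorem}[Informal Simulation Theorem]
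Fix $\gamma>0$ and let $d^{2+\gamma}\le n\le\mathrm{poly}(d)$. A polynomial-time quantum algorithm maps $\rho+\sigma G$ to a state within trace distance $o(1)$ of $\rho^{\otimes n}$, for every $\rho\succeq I/(2d)$, provided $\sigma^2$ is at most a small constant times $1/(nd)$.
\end{theorem}

Proposition~\ref{prop:converse} shows that no map of this kind exists when $n=o(d^2/\log d)$, even an inefficient one.

\paragraph{The computational phase diagram.} The next theorem combines Section~\ref{sec:problems} with Corollaries~\ref{cor:sparse} and~\ref{cor:product}.

\begin{theorem}[Informal Hardness Theorem]
Let $\theta=d^{-\eta}$ with $\eta>0$, and let $n=d^\nu$. Under the stated assumptions against quantum algorithms, the thresholds for $\nu$ are as follows.
\begin{center}\normalfont
\begin{tabular}{llll}
\toprule
Spike & Any algorithm & Polynomial time & Assumption\\
\midrule
$d^\beta$-sparse, $0<\beta<1$ & $1+\beta+2\eta$ & $1+\min\{2\beta,1\}+2\eta$ & planted clique\\
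product of $\ell\ge2$ factors & $1+1/\ell+2\eta$ & $2+2\eta$ & tensor PCA\\
\bottomrule
\end{tabular}
\end{center}
\end{theorem}

As in \cite{BB19}, hardness of planted clique at any small polynomial clique size already gives tight bounds in part of the diagram. Our results do not cover constant $\theta$.

Section~\ref{sec:problems} states the problems and assumptions, and Section~\ref{sec:background} recalls the classical reduction we start from. Section~\ref{sec:populations} introduces our subroutines. Section~\ref{sec:reduction} gives the reduction and its consequences. Sections~\ref{sec:decomp} and~\ref{sec:proof} prove its correctness, and Section~\ref{sec:converse} proves the converse.

\subsection{Outline of the Method}

\paragraph{Poisson populations.} We let the number of copies be Poisson. Such a collection is described by an intensity matrix $B\succeq0$ and has generating function $\exp(\tr Bu)$ in a matrix variable $u$. Pooling two collections multiplies their generating functions. Using $B+\sigma G$ in place of $B$ introduces an unwanted factor $\exp(\sigma^2\tr u^2/2)$, which records that the copies fluctuate too much.

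\paragraph{Antisymmetric states.} Independent classical noise can only increase these fluctuations. A random Slater determinant has smaller fluctuations than a Poisson population of the same intensity. Its generating function is $\det(I+bu)$, whose logarithm contains $-b^2\tr u^2/2$. Pooling in enough Slater determinants therefore cancels the Gaussian factor, at the price of higher-order terms.

\paragraph{Wishart corrections.} Subtracting $b$ times a Wishart matrix from the intensity contributes negative powers of $\det(I+bu)$. With powers of both signs available, we can cancel the higher-order terms up to any fixed degree. None of these corrections depends on $B$.

\paragraph{From generating functions to trace distance.} On top of a Poisson background of intensity $\mu I$, an error of degree $j$ costs about $(d/\mu)^{j/2}$ in trace norm. Since $\mu\approx n/d$, a fixed number of cancellations suffices when $n\ge d^{2+\gamma}$.

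\subsection{Related Work}

Quantum local asymptotic normality \cite{KG09} compares copies of a state with Gaussian models in both directions and with exact constants. It concerns fixed dimension and local neighborhoods of a state, and does not address running time. Our comparison goes in one direction and loses a constant factor. In exchange it is global, efficient and valid almost down to $n=d^2$.

Bresler and Harbuzova \cite{BH25} give classical reductions between the spiked covariance and spiked Wigner models. Lou, Bresler and Pananjady \cite{LBP24} build classical reductions by approximating signed kernels that change one noise distribution into another, which is close in spirit to our cancellation.

Several of our tools are standard. The cancellation of bosonic and fermionic determinants is familiar from physics, and the same factors appear in Thoma's classification \cite{Tho64}. We also use Bargmann's norm on entire functions \cite{Bar61}, moment matching by finite differences and Lindeberg's replacement argument.

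\subsection{Notation}

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. A \emph{standard GUE} matrix is a centered Gaussian Hermitian matrix $G$ with $\tr GH\sim\mathcal N(0,\|H\|_2^2)$ for every Hermitian $H$. A \emph{standard complex Gaussian} vector or matrix has independent circular Gaussian entries with $\E|z|^2=1$. When an algorithm receives a random input, its output state is averaged over that input. The notation $\tilde O$ hides factors polylogarithmic in $d$.

\section{Problems, Efficient Tests and Statistical Limits}\label{sec:problems}

\begin{definition}[Spiked State Detection]
Let $\mathcal V$ be a set of unit vectors in $\C^d$ and let $0<\theta\le1$. The input is $(I/d)^{\otimes n}$ under $H_0$, and $\rho_v^{\otimes n}$ for some $v\in\mathcal V$ under $H_1$.
\begin{itemize}
\item In $\pr{qspca}(n,k,d,\theta)$, the set $\mathcal V$ consists of the unit vectors with at most $k$ nonzero entries.
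\item In $\pr{qprod}(n,\ell,q,\theta)$, we have $d=q^\ell$ and $\mathcal V$ consists of the vectors $v_1\otimes\dots\otimes v_\ell$ with unit $v_i\in\C^q$.
\end{itemize}
\end{definition}

An algorithm \emph{solves} the problem if its Type I$+$II error, maximized over $v$, is at most $1/3$ for all large $d$. It is \emph{efficient} if it is a quantum algorithm running in time $\mathrm{poly}(n,d)$. There is no restriction on how it measures the copies.

Since the tests are quantum, our assumptions must concern quantum algorithms. The quantum version of the planted clique conjecture is used in \cite{SSW26} and discussed in \cite{HDK26}. We state it with a variable exponent. The usual conjecture implies the case $\alpha=1/2$, and smaller $\alpha$ gives a weaker assumption.

\begin{conjecture}[$\pr{pc}(\alpha)$]
For each fixed $0<\alpha'<\alpha$, no polynomial-time quantum algorithm distinguishes $\mathcal G(N,1/2)$ from the same graph with a uniformly planted clique of size $\lfloor N^{\alpha'}\rfloor$, with Type I$+$II error at most $1/2$ for all large $N$.
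\end{conjecture}

The second assumption is the usual threshold for tensor PCA \cite{MR14}. Known quantum algorithms give only polynomial speedups for this problem \cite{Has20}.

\begin{conjecture}[$\pr{tpca}(2\ell)$]
Let $W\in(\mathbb R^q)^{\otimes2\ell}$ have independent $\mathcal N(0,1)$ entries, and let $x$ be a uniformly random unit vector in $\mathbb R^q$. For each fixed $\delta>0$, no polynomial-time quantum algorithm distinguishes $W$ from $q^{\ell/2-\delta}x^{\otimes2\ell}+W$ with Type I$+$II error at most $1/2$ for all large $q$.
\end{conjecture}

\paragraph{Known benchmarks.} The next two propositions use standard arguments and are proved in Appendix~\ref{app}.

\begin{proposition}[Statistical Limits]\label{prop:stat}
With unlimited computation, $\pr{qspca}$ can be solved with $O(dk\log d/\theta^2)$ copies and needs $\Omega(dk/\theta^2)$ copies. For fixed $\ell$, the copy complexity of $\pr{qprod}$ is $\Theta(dq/\theta^2)$.
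\end{proposition}

\begin{proposition}[Efficient Tests]\label{prop:eff}
For every $\mathcal V$, an efficient algorithm solves spiked state detection with $O(d^2/\theta^2)$ copies. If $k\le d/2$, an efficient algorithm solves $\pr{qspca}$ with $O(dk^2\log d/\theta^2)$ copies.
\end{proposition}

\section{Background on Reductions}\label{sec:background}

Suppose an efficient map sends each hypothesis of a classical problem to within trace norm $o(1)$ of a mixture of states from the corresponding hypothesis of a quantum problem. Composing it with a quantum test gives a test for the classical problem, with error larger by $o(1)$. We use freely that the trace norm is convex and does not increase under quantum channels.

As usual, we describe reductions with exact arithmetic and exact Gaussian sampling. Sampling, diagonalization and the preparation of a known vector in $\C^d$ can all be done to any inverse polynomial accuracy in polynomial time. This changes our outputs by $o(1)$.

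We need one classical reduction. It is the composition of the subroutines $\pr{To-Bernoulli-Submatrix}$ and $\pr{Gaussianize}$ in \cite[Section 4.2]{BB19}, with edge densities $1$ and $1/2$. These subroutines come from \cite{BBH18,BBH19}.

\begin{lemma}[\cite{BB19}]\label{lem:pc}
There are a constant $c_0>0$ and a randomized polynomial-time map with the following property for $K=o(\sqrt N)$. Up to total variation $o(1)$, it sends $\mathcal G(N,1/2)$ to $W$, and sends the graph with a planted $K$-clique to $\lambda vv^\top+W$. Here $W$ is a $2N\times2N$ matrix with independent $\mathcal N(0,1)$ entries, $\lambda=c_0K/\sqrt{\log N}$, and $v=K^{-1/2}\mathbf 1_S$ for a uniformly random $K$-subset $S\subseteq[2N]$.
\end{lemma}

Real noise is easily converted to GUE noise. If $X=\lambda vv^\top+W$ with $v$ real, and $W'$ is an independent copy of $W$, then
\begin{equation}\label{eq:gue}
\tfrac12(X+X^\top)+\tfrac{\sqrt{-1}}2(W'-W'^\top)=\lambda vv^\dagger+G
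\end{equation}
with $G$ standard GUE.

\section{Poisson and Antisymmetric Populations}\label{sec:populations}

\begin{definition}[Population]
A \emph{population} is a sequence $T=(T_t)_{t\ge0}$ in which $T_t$ is an operator on $(\C^d)^{\otimes t}$ commuting with all permutations of the factors, and $\|T\|_1:=\sum_t\|T_t\|_1<\infty$. It is a \emph{state} if every $T_t\succeq0$ and $\sum_t\tr T_t=1$. Its \emph{generating function} is
$$F_T(u)=\sum_{t\ge0}\tr\big(T_t(I+u)^{\otimes t}\big),\qquad u\in\C^{d\times d},\quad\|I+u\|<1.$$
\end{definition}

A state is thus a random number of $d$-dimensional registers in exchangeable order. The entries of $T_t$ are the coefficient tensor of the polynomial $X\mapsto\tr(T_tX^{\otimes t})$ in the $d^2$ entries of $X$. This tensor is symmetric because $T_t$ commutes with permutations. Hence $F_T$ determines $T$. When $F_T$ extends to an entire function, we use the same symbol for the extension.

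The reduction uses three operations.

\paragraph{Poisson populations.} For $B\succeq0$, let $\Poi(B)_t=e^{-\tr B}B^{\otimes t}/t!$. To prepare this state, draw $t$ from the Poisson distribution with mean $\tr B$, and prepare $t$ copies of $B/\tr B$. The state $\Poi(0)$ has no registers.

\paragraph{Antisymmetric populations.} For $0\le b\le1$, let $\Ant(b)_t=b^t(1-b)^{d-t}\Pi_t$ for $t\le d$ and zero otherwise. Here $\Pi_t$ projects onto the antisymmetric subspace of $(\C^d)^{\otimes t}$. To prepare this state, select each standard basis vector independently with probability $b$, and form the Slater determinant of the selected vectors. This takes $\mathrm{poly}(d)$ gates \cite{AL97,BKS18}.

\paragraph{Merging.} Let $(S*T)_t$ be the average of $\sum_{j\le t}S_j\otimes T_{t-j}$ over conjugation by all permutations of the $t$ factors. For states, this means pooling the registers and shuffling them at random.

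\begin{lemma}[Generating Functions]\label{lem:gf}
We have $F_{S*T}=F_SF_T$ and $\|S*T\|_1\le\|S\|_1\|T\|_1$. Moreover,
$$F_{\Poi(B)}(u)=e^{\tr Bu}\qquad\text{and}\qquad F_{\Ant(b)}(u)=\det(I+bu).$$
In particular, merging is commutative and associative, and $\Poi(B)*\Poi(B')=\Poi(B+B')$.
\end{lemma}

\begin{proof}
The operator $X^{\otimes t}$ commutes with permutations, so shuffling does not change its expectation. This gives the product rule. The norm bound is the triangle inequality, and the Poisson formula is the exponential series. Finally, $\tr(\Pi_tX^{\otimes t})$ is the sum of the $t\times t$ principal minors of $X$. Therefore $\sum_tb^t(1-b)^{d-t}\tr(\Pi_tX^{\otimes t})=\det((1-b)I+bX)$. The last claims hold because generating functions determine populations.
\end{proof}

\section{The Reduction and Tight Lower Bounds for Quantum PCA}\label{sec:reduction}

Fix $\gamma\in(0,1/2]$. The reduction uses the following constants, which depend only on $\gamma$:
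\begin{equation}\label{eq:constants}
\begin{gathered}
r=\lceil6/\gamma\rceil,\qquad L=(r!)^2,\qquad b_i=\frac ir,\qquad m_i=\frac L{i^2}\binom ri\quad(1\le i\le r),\\
s=\frac{\sqrt L}r,\qquad h=\sum_{i\text{ odd}}m_ib_i,\qquad c_\gamma=\frac{s^2}{8h}.
\end{gathered}
\end{equation}
Each $m_i$ is an integer, and $h\ge m_1b_1=L\ge1$. The algorithm is shown in Figure~\ref{fig:alg}.

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm} $\pr{Gaussian-to-Population}$

\smallskip
\emph{Inputs}: A Hermitian matrix $Y\in\C^{d\times d}$, a background level $\mu\ge8h$ and a noise level $\sigma$ with $\sigma^2\le c_\gamma\mu$. Set $J=\lfloor\mu/(4h)\rfloor$, so that $\sigma^2\le Js^2$.
\begin{enumerate}
\item \emph{Complete the noise.} Draw a standard GUE matrix $G'$ and set $Y'=Y+\sqrt{Js^2-\sigma^2}\,G'$.
\item \emph{Subtract Wishart matrices.} For each even $i\le r$, let $W_i$ be the sum of $xx^\dagger$ over $Jm_i$ independent standard complex Gaussian vectors $x\in\C^d$. Set
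$$M=Y'-\sum_{i\text{ even}}b_i(W_i-Jm_iI)-JhI.$$
\item \emph{Prepare a Poisson population.} Prepare $\Poi(M)$ if $M\succeq0$, and $\Poi(0)$ otherwise.
\item \emph{Prepare antisymmetric populations.} For each odd $i\le r$, prepare $Jm_i$ independent copies of $\Ant(b_i)$.
\item \emph{Merge.} Output the merge of all the populations from Steps 3 and 4.
\end{enumerate}
\end{minipage}}
\caption{The reduction from a Gaussian matrix to a Poisson number of copies.}\label{fig:alg}
\end{figure}

\begin{theorem}[Gaussian-to-Population Reduction]\label{thm:main}
Fix $\gamma\in(0,1/2]$ and let $d$ be sufficiently large. Suppose that $d^{1+\gamma}\le\mu\le d^{1/\gamma}$ and $\sigma^2\le c_\gamma\mu$. For every Hermitian $B\succeq\mu I$, the output $\mathcal A(B+\sigma G)$ of $\pr{Gaussian-to-Population}$, with $G$ standard GUE, satisfies
$$\big\|\mathcal A(B+\sigma G)-\Poi(B)\big\|_1\le\frac1d.$$
The expected running time is polynomial in $d$ and $\tr B$.
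\end{theorem}

We prove this in Sections~\ref{sec:decomp} and~\ref{sec:proof}. Stopping the algorithm at a large enough polynomial time bound changes its output by $o(1)$. We first derive the consequences. Given that it has $t$ registers, $\Poi(B)$ equals $(B/\tr B)^{\otimes t}$. So if $\tr B\ge2n$, keeping the first $n$ registers gives $(B/\tr B)^{\otimes n}$, except with probability $e^{-\tr B/8}$.

\begin{corollary}[Simulating Copies]\label{cor:copies}
Let $0<\kappa\le1$, and suppose that $d^{1+\gamma}\le2\kappa n/d\le d^{1/\gamma}$ and $\sigma^2\le c_\gamma\kappa/(2nd)$. One efficient algorithm maps $\rho+\sigma G$ to $\rho^{\otimes n}$ within trace norm $o(1)$, for all states $\rho\succeq\kappa I/d$.
\end{corollary}

\begin{proof}
Multiply the input by $2n$. Apply Theorem~\ref{thm:main} with $B=2n\rho$ and $\mu=2\kappa n/d$, and keep $n$ registers.
\end{proof}

\begin{corollary}[Transferring Spikes]\label{cor:spike}
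Let $d_0\le d\le\mathrm{poly}(d_0)$ and $\mu=c_\gamma\lambda^2/\theta^2$. Suppose that $d_0^{1+\gamma}\le\mu\le d_0^{1/\gamma}$ and $n\le\mu d/2$. Let $G$ be a $d_0\times d_0$ standard GUE matrix. One efficient algorithm maps $G$ to $(I/d)^{\otimes n}$, and maps $\lambda vv^\dagger+G$ to $\rho_v^{\otimes n}$ for every unit $v\in\C^{d_0}\subseteq\C^d$. The errors in trace norm are $o(1)$ as $d_0\to\infty$.
\end{corollary}

\begin{proof}
Given the input $Y$, form $\mu I+(\mu\theta/\lambda)Y$. This equals $B+\sigma G$ with $\sigma^2=c_\gamma\mu$, where $B=\mu I$ or $B=\mu(I+\theta vv^\dagger)$. Theorem~\ref{thm:main} in dimension $d_0$ produces $\Poi(B)$ within $1/d_0$. Embed each register in $\C^d$, and merge with the Poisson population of intensity $\mu$ times the projector onto the other $d-d_0$ coordinates. This gives $\Poi(\mu I_d)$ or $\Poi(\mu(I_d+\theta vv^\dagger))$. Both intensities have trace at least $\mu d\ge2n$, so we can keep $n$ registers.
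\end{proof}

\begin{corollary}[Lower Bounds for Sparse Spikes]\label{cor:sparse}
Assume $\pr{pc}(\alpha)$ for some $\alpha\in(0,1/2]$. Fix $\beta\in(0,1]$ and $\eta,\nu>0$, and write $\beta_*=\min\{\beta,\alpha\}$. If
$$\eta>\beta_*\Big(\frac1{2\alpha}-1\Big)\qquad\text{and}\qquad\nu<1+2\beta_*+2\eta,$$
then no efficient algorithm solves $\pr{qspca}(\lceil d^\nu\rceil,\lceil d^\beta\rceil,d,d^{-\eta})$.
\end{corollary}

For $\alpha=1/2$ the first condition is just $\eta>0$, and the bound matches Proposition~\ref{prop:eff} at every sparsity. For smaller $\alpha$, it still matches whenever $\beta\le\alpha$ and the first condition holds.

\begin{proof}
Both inequalities are strict, so we can choose $0<\beta'<\alpha'<\alpha$ with $\beta'<\beta_*$ such that
$$2\beta'+2\eta>\beta'/\alpha'\qquad\text{and}\qquad\nu<1+2\beta'+2\eta.$$
Given a graph on $N$ vertices, set $K=\lfloor N^{\alpha'}\rfloor$, $d=\lceil N^{\alpha'/\beta'}\rceil$ and $d_0=2N$. For large $N$ we have $d_0\le d$ and $K\le d^\beta$. Lemma~\ref{lem:pc} and \eqref{eq:gue} produce $G$ or $\lambda vv^\dagger+G$, where $v$ is $K$-sparse and $\lambda=d^{\beta'-o(1)}$.

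Now $\lambda^2/\theta^2=d^{2\beta'+2\eta-o(1)}$, while $d_0=d^{\beta'/\alpha'+o(1)}$. By the first inequality, $\mu=c_\gamma\lambda^2/\theta^2$ lies in $[d_0^{1+\gamma},d_0^{1/\gamma}]$ for a small enough fixed $\gamma$ and all large $N$. By the second, $\lceil d^\nu\rceil\le\mu d/2$. So Corollary~\ref{cor:spike} applies. An efficient solver would then detect the clique with error $1/3+o(1)$, contradicting $\pr{pc}(\alpha)$.
\end{proof}

\begin{corollary}[Lower Bounds for Product Spikes]\label{cor:product}
Fix $\ell\ge2$ and assume $\pr{tpca}(2\ell)$. If $\eta>0$ and $\nu<2+2\eta$, then no efficient algorithm solves $\pr{qprod}(\lceil d^\nu\rceil,\ell,q,d^{-\eta})$, where $d=q^\ell$.
\end{corollary}

\begin{proof}
Choose $0<\delta<\ell\eta$ with $\nu<2+2\eta-2\delta/\ell$. Flatten the input tensor to a $d\times d$ matrix. Its spike is $\lambda vv^\top$ with $v=x^{\otimes\ell}$ and $\lambda^2=d^{1-2\delta/\ell}$. The exponent of $d$ in $\lambda^2/\theta^2$ is $1+2\eta-2\delta/\ell$, which exceeds both $1$ and $\nu-1$. Apply \eqref{eq:gue} and then Corollary~\ref{cor:spike} with $d_0=d$.
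\end{proof}

\section{Cancellation and Comparison of Generating Functions}\label{sec:decomp}

In this section and the next, $C,C_1$ and $c$ denote positive constants depending only on $\gamma$. The values of $C$ and $c$ may change from line to line.

We split the noise and the corrections into $J$ independent \emph{packets}. One packet consists of a centered random matrix and a state:
\begin{equation}\label{eq:packet}
\Delta=sG-\sum_{i\text{ even}}b_i\sum_{a=1}^{m_i}\big(x_{ia}x_{ia}^\dagger-I\big),\qquad\Lambda=\mathop{*}_{i\text{ odd}}\Ant(b_i)^{*m_i}.
\end{equation}
Here $G$ is standard GUE, the $x_{ia}$ are standard complex Gaussian vectors, and all are independent. On input $B+\sigma G$, the matrix $M$ in Step 2 has the law of $B+\sum_{p=1}^J(\Delta_p-hI)$ for independent copies $\Delta_p$ of $\Delta$. Step 4 prepares $\Lambda^{*J}$.

The constants \eqref{eq:constants} were chosen so that one packet has no effect at low order.

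\begin{lemma}[Cancellation]\label{lem:cancel}
Near $u=0$,
$$\E\big[e^{\tr\Delta u}\big]\,e^{-h\tr u}\,F_\Lambda(u)=1+O(\|u\|^{r+2}).$$
That is, its homogeneous parts of degrees $1,\dots,r+1$ vanish.
\end{lemma}

\begin{proof}
For small $u$, the Gaussian integrals are
$$\E e^{s\tr Gu}=e^{s^2\tr u^2/2}\qquad\text{and}\qquad\E e^{-b\,x^\dagger ux}=\det(I+bu)^{-1}.$$
By Lemma~\ref{lem:gf} and the definition of $h$, the logarithm of the left side is
\begin{align*}
&\frac{s^2}2\tr u^2+\sum_{i=1}^r(-1)^{i+1}m_i\big(\log\det(I+b_iu)-b_i\tr u\big)\\
&\qquad=\frac{s^2}2\tr u^2+\sum_{j\ge2}\frac{(-1)^{j+1}L\tr u^j}{j\,r^j}\sum_{i=1}^r(-1)^{i+1}\binom ri i^{j-2}.
\end{align*}
An $r$th finite difference annihilates polynomials of degree less than $r$. So the inner sum equals $1$ for $j=2$ and vanishes for $3\le j\le r+1$. The term $j=2$ is $-L\tr u^2/(2r^2)$, which cancels $s^2\tr u^2/2$.
\end{proof}

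To convert this into a bound in trace norm, we use the Bargmann norm. Let $Z$ be a $d\times d$ standard complex Gaussian matrix. For an entire function $f$ of a matrix, let $f_j$ be its homogeneous part of degree $j$, and put $\|f\|_{\mathcal B}^2=\E|f(Z)|^2$. Distinct monomials are orthogonal, and $\E|z^a|^2=a!$ for a single entry $z$. This has three consequences.
\begin{enumerate}
\item[(B1)] We have $\E|f(Z/\sqrt\tau)|^2=\sum_j\tau^{-j}\|f_j\|_{\mathcal B}^2$ for every $\tau>0$.
\item[(B2)] If $f$ is homogeneous of degree $j$, then $\|f\|_{\mathcal B}^2$ is $j!$ times the squared Euclidean norm of its symmetric coefficient tensor. The corresponding inner product of $(\tr Au)^j$ and $(\tr A'u)^j$ is $j!\,(\tr A^\dagger A')^j$.
\item[(B3)] If $f$ and $g$ are homogeneous of degrees $j$ and $j'$, then $\|fg\|_{\mathcal B}^2\le\binom{j+j'}j\|f\|_{\mathcal B}^2\|g\|_{\mathcal B}^2$. This follows from (B2), since symmetrizing a tensor does not increase its norm.
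\end{enumerate}

\begin{lemma}[Comparison on a Poisson Background]\label{lem:norm}
Let $\tau>0$, and let $T$ be a population with $F_T(u)=e^{\tau\tr u}f(u)$ for an entire function $f$. Then
$$\|T\|_1^2\le\sum_{j\ge0}\tau^{-j}\|f_j\|_{\mathcal B}^2.$$
\end{lemma}

\begin{proof}
Since $\|T_t\|_1\le d^{t/2}\|T_t\|_2$, the Cauchy--Schwarz inequality gives
$$\|T\|_1^2\le\sum_t\frac{(\tau d)^t}{t!}\cdot\sum_t\frac{t!}{\tau^t}\|T_t\|_2^2=e^{\tau d}\sum_t\frac{t!}{\tau^t}\|T_t\|_2^2.$$
The degree $t$ part of $X\mapsto F_T(X-I)$ is $\tr(T_tX^{\otimes t})$. By (B1) and (B2), the last sum equals
$$\E\big|F_T(Z/\sqrt\tau-I)\big|^2=\E\Big[e^{2\sqrt\tau\,\mathrm{Re}\tr Z-2\tau d}\,\big|f(Z/\sqrt\tau-I)\big|^2\Big].$$
The density of $Z$ is proportional to $e^{-\|Z\|_2^2}$, and
$$-\|Z\|_2^2+2\sqrt\tau\,\mathrm{Re}\tr Z=-\|Z-\sqrt\tau I\|_2^2+\tau d.$$
After shifting $Z$ by $\sqrt\tau I$, the expectation becomes $e^{-\tau d}\,\E|f(Z/\sqrt\tau)|^2$. Now apply (B1).
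\end{proof}

The function in Lemma~\ref{lem:cancel} need not be entire, so we truncate $\Delta$. We have
$$\|\Delta\|_2\le s\|G\|_2+\sum_{i,a}\big(\|x_{ia}\|^2+\sqrt d\big),$$
where $\|G\|_2^2$ is $\chi^2$ with $d^2$ degrees of freedom and each $\|x_{ia}\|^2$ is a sum of $d$ independent unit exponentials. Hence, for a large enough $C_1$,
\begin{equation}\label{eq:tail}
\Prob\big[\|\Delta\|_2>C_1d\big]\le e^{-d},\qquad\E\|\Delta\|_2^{2j}\le Cd^{2j}\quad(j\le r+1).
\end{equation}
Define
$$\bar\Delta=\Delta\cdot\mathbf 1\{\|\Delta\|_2\le C_1d\},\qquad g(u)=\E\big[e^{\tr\bar\Delta u}\big]\,e^{-h\tr u}\,F_\Lambda(u).$$
The function $g$ is entire and $g(0)=1$.

\begin{lemma}[Size of the Remainder]\label{lem:remainder}
For all $j\ge0$ we have $\|g_j\|_{\mathcal B}^2\le(Cd)^j$. For $1\le j\le r+1$ we have $\|g_j\|_{\mathcal B}^2\le Ce^{-d/2}$.
\end{lemma}

\begin{proof}
Call an entire function $f$ \emph{$A$-bounded} if $\|f_j\|_{\mathcal B}^2\le(Ad)^j$ for all $j\ge0$. By (B3), the degree $j$ part of a product of two $A$-bounded functions has norm at most $(j+1)(2Ad)^{j/2}$. So the product is $8A$-bounded. The number of factors in $g$ depends only on $\gamma$, and it is enough to treat each one.
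\begin{itemize}
\item The degree $j$ part of $e^{-h\tr u}$ has squared norm $(h^2d)^j/j!$.
\item The degree $j$ part of $\det(I+bu)$ is $b^j$ times a signed sum of $\binom djj!$ distinct multilinear monomials. Its squared norm is at most $d^j$.
\item Let $f(u)=\E e^{\tr\bar\Delta u}$, and let $\bar\Delta'$ be an independent copy of $\bar\Delta$. By (B2),
$$\|f_j\|_{\mathcal B}^2=\frac1{j!}\E(\tr\bar\Delta\bar\Delta')^j\le\frac1{j!}\E|\tr\Delta\bar\Delta'|^j.$$
Fix a Hermitian $H$. Then $\tr GH$ is Gaussian with variance $\|H\|_2^2$. Also, $x^\dagger Hx-\tr H$ is a sum of independent centered exponentials weighted by the eigenvalues of $H$. By Bernstein's inequality \cite{Ver18}, $\E|\tr\Delta H|^j\le(Cj\|H\|_2)^j$. Taking $H=\bar\Delta'$ gives $\|f_j\|_{\mathcal B}^2\le(Cjd)^j/j!\le(eCd)^j$.
\end{itemize}
This proves the first claim.

For the second, let $f^\circ_j(u)=\E(\tr\Delta u)^j/j!$ be the untruncated version of $f_j$. We have $f_0=f_0^\circ=1$. For $1\le j\le r+1$, (B2), Cauchy--Schwarz and \eqref{eq:tail} give
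$$\|f_j-f^\circ_j\|_{\mathcal B}\le\E\big[\|\Delta\|_2^j\,\mathbf 1\{\|\Delta\|_2>C_1d\}\big]\le Cd^je^{-d/2}.$$
Write $w(u)=e^{-h\tr u}F_\Lambda(u)$, which is $C$-bounded. For $1\le j\le r+1$, Lemma~\ref{lem:cancel} says that $\sum_{i\le j}f_i^\circ w_{j-i}=0$. Therefore $g_j=\sum_{i\le j}(f_i-f_i^\circ)w_{j-i}$, and (B3) gives $\|g_j\|_{\mathcal B}\le Cd^{r+1}e^{-d/2}\le Ce^{-d/4}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We add the packets one at a time. The first proposition shows that a single packet is almost invisible on a Poisson background. The second shows that enough background is always left. Throughout, $d$ is large, $d^{1+\gamma}\le\mu\le d^{1/\gamma}$ and $J\le\mu$. In particular, $\mu/2\ge C_1d+h$.

\begin{proposition}[Adding One Packet]\label{prop:one}
For every fixed $B'\succeq(\mu/2)I$, the matrix $B'+\bar\Delta-hI$ is positive semidefinite, and
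$$\big\|\E\,\Poi(B'+\bar\Delta-hI)*\Lambda-\Poi(B')\big\|_1\le\epsilon:=C(d/\mu)^{r/2+1}+Ce^{-d/4}.$$
\end{proposition}

\begin{proof}
Positivity holds because $\|\bar\Delta\|\le C_1d$. By Lemma~\ref{lem:gf}, the difference equals $\Poi(B'-\frac\mu2I)*T$, where
$$T=\E\,\Poi\big(\tfrac\mu2I+\bar\Delta-hI\big)*\Lambda-\Poi\big(\tfrac\mu2I\big).$$
The first factor is a state, so it suffices to bound $\|T\|_1$. We have $F_T(u)=e^{(\mu/2)\tr u}(g(u)-1)$. Lemmas~\ref{lem:norm} and~\ref{lem:remainder} give
$$\|T\|_1^2\le Ce^{-d/2}+\sum_{j\ge r+2}\Big(\frac{2Cd}\mu\Big)^j.$$
Since $d/\mu\le d^{-\gamma}$, the series is at most twice its first term for large $d$.
\end{proof}

For $0\le p\le J$, let $B_p=B+\sum_{i\le p}(\bar\Delta_i-hI)$, where $\bar\Delta_i$ is the truncation of $\Delta_i$.

\begin{proposition}[Preserving the Background]\label{prop:bg}
For each $0\le p\le J$, we have $B_p\succeq(\mu/2)I$ except with probability $(J+1)e^{-d}$.
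\end{proposition}

\begin{proof}
By \eqref{eq:tail}, $\bar\Delta_i=\Delta_i$ for all $i\le p$ except with probability $Je^{-d}$. Since $B\succeq\mu I$ and $ph\le\mu/4$, it remains to show that $\|\sum_{i\le p}\Delta_i\|\le\mu/4$ except with probability $e^{-d}$.

Fix a unit vector $y$. The variables $y^\dagger\Delta_iy$ are independent and centered. Each is a fixed linear combination of one standard Gaussian and boundedly many centered unit exponentials. As $p\le\mu$, Bernstein's inequality gives
$$\Prob\Big[\Big|\sum_{i\le p}y^\dagger\Delta_iy\Big|>\frac\mu8\Big]\le2e^{-c\mu}.$$
The unit sphere of $\C^d$ has a $1/4$-net with at most $9^{2d}$ points. The norm of a Hermitian matrix is at most twice the largest absolute value of its quadratic form on this net. The union bound is $2\cdot9^{2d}e^{-c\mu}$, which is at most $e^{-d}$ because $\mu\ge d^{1+\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
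Let $\Poi_+(M)$ be $\Poi(M)$ if $M\succeq0$, and $\Poi(0)$ otherwise. Define the states
$$H_p=\E\,\Poi_+(B_p)*\Lambda^{*p},\qquad0\le p\le J,$$
so that $H_0=\Poi(B)$. The output of the algorithm is given by the formula for $H_J$ with untruncated packets. By \eqref{eq:tail}, it is within $2Je^{-d}$ of $H_J$.

To compare $H_p$ with $H_{p-1}$, condition on $B_{p-1}$, which is independent of $\bar\Delta_p$. If $B_{p-1}\succeq(\mu/2)I$, the conditional difference is the population in Proposition~\ref{prop:one}, merged with the state $\Lambda^{*(p-1)}$. Its trace norm is at most $\epsilon$. Otherwise it is a difference of two states, and has trace norm at most $2$. Proposition~\ref{prop:bg} now gives
$$\|H_p-H_{p-1}\|_1\le\epsilon+2(J+1)e^{-d}.$$
Summing over $p$ and using $J\le\mu\le d^{1/\gamma}$, we obtain
$$\|\mathcal A(B+\sigma G)-\Poi(B)\|_1\le Cd\,(d/\mu)^{r/2}+C\mu^2e^{-d/4}\le Cd^{1-\gamma r/2}+Cd^{2/\gamma}e^{-d/4}.$$
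Since $\gamma r\ge6$, this is at most $1/d$ for large $d$.

The algorithm samples $O(\mu)$ Gaussian vectors and prepares $O(\mu)$ Slater determinants. It diagonalizes one matrix and prepares, in expectation, $O(\tr B)$ further registers. This gives the running time.
\end{proof}

\section{A Lower Bound on the Number of Simulated Copies}\label{sec:converse}

The condition $n\ge d^{2+\gamma}$ is close to necessary. A simulation with constant loss must respond to each of the $d^2$ coordinates of its input, and too few registers cannot hold that much information.

\begin{proposition}\label{prop:converse}
There is an absolute constant $\epsilon_0>0$ with the following property. Fix $c>0$, let $d$ be a power of $2$ and let $\sigma^2=c/(nd)$. Suppose that some map from classical inputs to quantum states sends $\rho+\sigma G$ to within trace norm $\epsilon_0$ of $\rho^{\otimes n}$, for every state $\rho\succeq I/(2d)$. Then $n\ge c'd^2/\log d$, where $c'>0$ depends only on $c$.
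\end{proposition}

\begin{proof}
Let $P_a$ range over the $d^2-1$ nonidentity Pauli matrices. The coordinates $G_a=\tr(GP_a)/\sqrt d$ are independent standard Gaussians. Run the map on $I/d+\sigma G$ and call the output system $Q$. Let $\omega$ be its state, and let $\omega_a(z)$ be its state given $G_a=z$.

Put $\rho_a=(I+P_a/(2\sqrt n))/d$. Measuring $P_a$ on $n$ copies of $I/d$ or of $\rho_a$ gives binomial counts with success probabilities $1/2$ and $1/2+1/(4\sqrt n)$. These laws are at total variation distance bounded below uniformly in $n$. So $\|\rho_a^{\otimes n}-(I/d)^{\otimes n}\|_1\ge3\epsilon_0$ for an absolute constant $\epsilon_0$.

Replacing $I/d$ by $\rho_a$ in the input is the same as shifting $G_a$ by $t=1/(2\sqrt c)$. With $R(z)=e^{tz-t^2/2}$, the output then changes by $\E[(R(G_a)-1)(\omega_a(G_a)-\omega)]$. This change has trace norm at least $\epsilon_0$. By Cauchy--Schwarz and the quantum Pinsker inequality,
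$$\epsilon_0^2\le e^{t^2}\,\E\|\omega_a(G_a)-\omega\|_1^2\le2e^{t^2}I(G_a;Q).$$
The $G_a$ are independent, so strong subadditivity gives $\sum_aI(G_a;Q)\le I(G;Q)\le n\log d$. Summing over $a$ proves the claim.
\end{proof}

\section{Discussion and Open Problems}

\paragraph{Estimation.} The lower bounds also apply to finding the spike. Suppose an efficient algorithm outputs a unit vector $\hat v$ with $|\langle\hat v,v\rangle|^2\ge1/2$, with probability at least $0.9$. Measuring $\hat v\hat v^\dagger$ on $O(d/\theta^2)$ fresh copies then solves detection, by the count test in Appendix~\ref{app}. These extra copies are polynomially fewer than the thresholds in Corollaries~\ref{cor:sparse} and~\ref{cor:product}.

\paragraph{Other structures.} Theorem~\ref{thm:main} uses nothing about $B$ except $B\succeq\mu I$. Within its parameter range, every statistical or quantum computational lower bound for a Gaussian matrix model therefore transfers to copies of the corresponding states, with a constant factor loss.

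\subsection{Open Problems}
\begin{itemize}
\item \textbf{Strong spikes.} We need $\theta$ to be polynomially small. Does the bound $d\min\{k^2,d\}/\theta^2$ hold at constant $\theta$? Proposition~\ref{prop:converse} suggests that this needs a reduction tailored to the spike.
\item \textbf{The reverse reduction.} Can $n\ge d^{2+\gamma}$ copies of a well-conditioned state be measured efficiently so as to produce $\rho+\sigma G$, in total variation, with $\sigma^2=O(1/(nd))$? This would make the quantum and Gaussian problems equivalent.
\item \textbf{Many-body states.} Is there an analogue of Theorem~\ref{thm:main} for fermionic Gaussian states, with running time polynomial in the number of modes?
\end{itemize}

\appendix
\section{Statistical Limits and Efficient Tests}\label{app}

Throughout we use the identity $\rho_v-I/d=\frac\theta{d+\theta}(vv^\dagger-I/d)$.

\begin{proof}[Proof of Proposition \ref{prop:stat}]
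\emph{Upper bounds.} Choose a finite set $\mathcal S$ of unit vectors such that every $v\in\mathcal V$ has some $w\in\mathcal S$ with $|\langle v,w\rangle|^2\ge1/2$. Standard nets give $\log|\mathcal S|=O(k\log d)$ for sparse vectors, and $\log|\mathcal S|=O(q)$ for product vectors with $\ell$ fixed.

For $w\in\mathcal S$, the \emph{count test} measures $ww^\dagger$ on every copy and accepts if more than $(n/d)(1+\theta/8)$ copies click. Let $\Pi_w$ be its accepting projector. The click probability is $1/d$ under $H_0$. It is at least $(1+\theta/4)/d$ under $\rho_v$ when $|\langle v,w\rangle|^2\ge1/2$ and $d\ge5$. By Chernoff bounds, the test errs in each case with probability $e^{-\Omega(n\theta^2/d)}$.

We combine these tests as in \cite{HLM17}. Let $Q$ project onto the eigenspaces of $\sum_w\Pi_w$ with eigenvalue at least $1/400$, and take $n\ge Cd\log(2|\mathcal S|)/\theta^2$. Under $H_0$, the projector $Q$ accepts with probability at most $400|\mathcal S|e^{-\Omega(n\theta^2/d)}\le0.01$. Under $H_1$, write $\omega=\rho_v^{\otimes n}$ and choose $w$ with $\tr\omega\Pi_w\ge0.99$. Since $(I-Q)\Pi_w(I-Q)\preceq I/400$,
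$$\|Q\sqrt\omega\|_2\ge\|\Pi_w\sqrt\omega\|_2-\|\Pi_w(I-Q)\|\ge\sqrt{0.99}-0.05.$$
So $Q$ accepts with probability at least $0.89$.

\emph{Lower bounds.} In both problems $\mathcal V$ contains every unit vector on some set of $m$ coordinates, with $m=k$ or $m=q$. Let $v$ and $v'$ be independent, with independent entries $\pm m^{-1/2}$ on those coordinates. We have $0\le d\tr\rho_v\rho_{v'}\le1+\theta^2\langle v,v'\rangle^2/d$. Comparing the trace norm with the Hilbert--Schmidt norm gives
$$\big\|\E\rho_v^{\otimes n}-(I/d)^{\otimes n}\big\|_1^2\le\E(d\tr\rho_v\rho_{v'})^n-1\le\E e^{n\theta^2\langle v,v'\rangle^2/d}-1\le\Big(1-\frac{2n\theta^2}{dm}\Big)^{-1/2}-1.$$
The last step holds because $\langle v,v'\rangle$ is an average of $m$ independent signs. If $n\le dm/(4\theta^2)$, the right side is at most $\sqrt2-1$, and every test has error greater than $2/3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eff}]
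By \cite[Theorem 1.4]{BOW19} and the implementation given there, circuits of size $\mathrm{poly}(n,d)$ distinguish $\rho=I/d$ from $\|\rho-I/d\|_2>\epsilon$ with $O(1/\epsilon^2)$ copies. Since $\|\rho_v-I/d\|_2>\theta/(3d)$, this proves the first claim.

If $v$ is $k$-sparse, some coordinate has $|v_i|^2\ge1/k$. For $k\le d/2$, measuring $\rho_v$ in the standard basis gives outcome $i$ with probability at least $(1+\theta/(4k))/d$. Accept if some outcome occurs more than $(n/d)(1+\theta/(8k))$ times. A Chernoff bound and a union bound over the $d$ outcomes prove the second claim.
\end{proof}

\end{document}
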